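\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\tw}{\tilde\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bf An effective spanning theorem for\\[4pt] vertex operator algebras}
\end{center}
\begin{center}
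Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Karel--Li spanning theorem is made quantitative for vertex operator
algebras with a finite-dimensional generating subspace of weak PBW-type.
For these algebras, Zhu's modular invariance theorem is then proved without
$C_2$-cofiniteness. The holomorphic ones are shown to be $C_2$-cofinite,
with $V/C_2(V)$ vanishing above the sharp weight $c/4$, and the simple
unitary ones are shown to be strongly local. A minimal generating subspace
of the moonshine module is determined.
\end{abstract}

\section{Introduction}
Many vertex operator algebras are spanned by ordered monomials in the modes
of a few fields, just as an enveloping algebra is spanned by
Poincar\'e--Birkhoff--Witt (PBW) monomials. Karel and Li [KL] found the
general form of this phenomenon. Let $V=\bigoplus_{n\ge0}V_{(n)}$ with
$V_{(0)}=\C\one$, and let $U$ be a graded complement of $C_1(V)$ in the
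positive weight part. Their main theorem says that the ordered monomials in
the modes of $U$ span a dense subspace of the universal enveloping algebra
of $V$. Hence $V$ and its lowest weight modules are spanned by such
monomials. One says that $V$ is \emph{$C_1$-cofinite}, or strongly finitely
generated, if $\dim U<\infty$.

Spanning sets with fewer repeated modes were later obtained by Gaberdiel and
Neitzke [GN] and by Buhl [Bu], using the larger space $V/C_2(V)$. Li [Li]
extended the theory to more general graded vertex algebras. These theorems
control which monomials are needed, but not the coefficients with which they
occur. So $C_1$-cofiniteness bounds the dimensions of weight spaces, while
the analytic theory has usually required $C_2$-cofiniteness.

Here we bound the coefficients. Suppose that $V$ is $C_1$-cofinite. We prove
that when a monomial is rewritten in terms of ordered ones, each unit of
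weight lost costs at most a fixed polynomial in the weight of the monomial
and the levels through which it passes (Theorem \ref{tmain}). It follows
that the eigenvalues of any zero mode grow polynomially with the level. The
induction on weight that we use comes from Watts [Wa] and [KL]. Our estimate
allows $C_1$-cofiniteness to replace $C_2$-cofiniteness in several places.

Zhu [Z] proved that the trace functions of a rational $C_2$-cofinite vertex
operator algebra span a representation of $SL_2(\Z)$ (see also [DLM], [M]).
It was noted in [KL, Remark 3.19] that rationality can be weakened to
semisimplicity of Zhu's algebra $A(V)$. We show that $C_2$-cofiniteness can
at the same time be weakened to $C_1$-cofiniteness (Theorem \ref{tmod}).
Zhu's differential equations are not available here, and we use instead a
differential inequality and the Phragm\'en--Lindel\"of principle.

Zhu conjectured that rationality implies $C_2$-cofiniteness. This is open.
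It was recently proved by Sun and Yang [SY] for algebras generated by
$V_{(1)}$ or strongly generated by $V_{(2)}$. We prove it for all
$C_1$-cofinite holomorphic vertex operator algebras, in the precise form
\[
V_{(k)}\subseteq C_2(V)\qquad\text{for all }k>c/4,
\]
where $c$ is the central charge (Theorem \ref{thol}). Thus the generating
subspace $U$ is either infinite-dimensional or concentrated in weights at
most $c/4$. The bound for $C_2(V)$ is attained at every possible central
charge, and we have not found it in the literature even for $C_2$-cofinite
$V$. Relations between modularity and the structure of $V/C_2(V)$ were
studied earlier in [GK] and [GG].

Carpi, Kawahigashi, Longo and Weiner [CKLW] conjectured that every simple
unitary vertex operator algebra is strongly local, and hence generates a
conformal net. The strongly rational case was proved in [O], building on
[CTW] and [CT]. The energy estimates of [O] start from a bound supplied by
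$C_2$-cofiniteness. With our estimate as the starting point, the same method
gives optimal energy bounds and strong locality for every $C_1$-cofinite
simple unitary vertex operator algebra, rational or not (Theorem \ref{tuni}
and Corollary \ref{cloc}).

Karel and Li showed that the moonshine module has a finite-dimensional
generating subspace of weak PBW-type. We determine a minimal one; it lies in
weights $2$ and $3$ (Theorem \ref{tmoon}).

We do not prove either conjecture in full. We assume $C_1$-cofiniteness
throughout, and our result on Zhu's conjecture covers only algebras with one
irreducible module.

The paper is arranged as follows. Section 2 concerns normal ordering, and
Section 3 contains the effective spanning theorem. Sections 4, 5 and 6 treat
trace functions, holomorphic algebras and unitary algebras. The moonshine
module is the subject of Section 7.

\section{Monomials and normal ordering}
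Our terminology is that of [FLM] and [FHL]. We fix a vertex operator algebra
$V=\bigoplus_{n\ge0}V_{(n)}$ of central charge $c$ with $V_{(0)}=\C\one$,
and put $V_+=\bigoplus_{n>0}V_{(n)}$ and
$V_{\le k}=\bigoplus_{n\le k}V_{(n)}$. The space $C_1(V)$ is spanned by
$L(-1)V$ and the vectors $a_{-1}b$ with $a,b\in V_+$. The space $C_2(V)$ is
spanned by all $a_{-2}b$, and is contained in $C_1(V)$.

\emph{Throughout the paper we assume that $\dim V/C_1(V)<\infty$.} We fix a
graded subspace $U$ with $V_+=U\oplus C_1(V)$, a homogeneous basis $\{u^i\}$
of $U$, and an integer $D\ge1$ bounding the weights $\Delta_i=\wt u^i$.

\begin{prop}[{[KL, Proposition 3.4]}]\label{pkl}
The vectors $u^{i_1}_{-k_1}\cdots u^{i_r}_{-k_r}\one$ with $r\ge0$ and
$k_j\ge1$ span $V$.
\end{prop}

A \emph{graded module} will mean an $\N$-graded weak $V$-module
$W=\bigoplus_{n\ge0}W(n)$. It is of \emph{finite type} if it is generated by
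$W(0)$ and $\dim W(0)<\infty$. For homogeneous $a$ put
$J_m(a)=a_{\wt a-1+m}$, and extend linearly. This operator lowers the level
$n$ by $m$. We also write $o(a)=J_0(a)$.

\begin{de}
A \emph{monomial} is a word $X=J_{m_1}(u^{i_1})\cdots J_{m_r}(u^{i_r})$, and
its \emph{weight} is $|X|=\sum_j\Delta_{i_j}$. It is \emph{standard} if the
pairs $(m_j,i_j)$ are lexicographically nondecreasing. It is
\emph{creating} if it is standard and all $m_j<0$. It is an
\emph{$(l,n)$-monomial} if the levels
$l,\ l-m_r,\ l-m_r-m_{r-1},\dots,\ l-\sum_jm_j$ all lie in $[0,n]$.
\end{de}

Let $u$ have weight $\Delta\ge1$ and let $k\ge1$. Two special cases of the
Jacobi identity are
\begin{align}
[J_m(u),J_{m'}(b)]&=\sum_{j\ge0}\binom{m+\Delta-1}{j}J_{m+m'}(u_jb),
\label{ecomm}\\
\sum_{i\ge0}\binom{\Delta-1}{i}J_m(u_{i-k}b)
&=\sum_{j<0}\binom{-j-1}{k-1}J_j(u)J_{m-j}(b)\nonumber\\
&\qquad+\sum_{j\ge0}\binom{-j-1}{k-1}J_{m-j}(b)J_j(u).\label{enorm}
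\end{align}

\begin{lem}\label{lnorm}
For homogeneous $a\in V$, the operator $J_m(a)$ is a finite linear
combination, independent of $m$ and of the module, of sums
\begin{equation}\label{esum}
\sum_{\substack{m_1+\dots+m_r=m\\ m_1,\dots,m_s<0\le m_{s+1},\dots,m_r}}
p_1(m_1)\cdots p_r(m_r)\,J_{m_1}(u^{i_1})\cdots J_{m_r}(u^{i_r}),
\end{equation}
where the $p_j$ are polynomials and
$\sum_j(\Delta_{i_j}+\deg p_j)\le\wt a$.

Consequently, for $0\le l,l'\le n$, the operator $J_{l-l'}(a)$ agrees on
$W(l)$ with a combination of $(l,n)$-monomials of weight at most $\wt a$,
whose coefficients have absolute sum at most $C_a(n+1)^{\wt a}$.
\end{lem}

\begin{proof}
We use induction on $\wt a$, the case $a=\one$ being clear. By Proposition
\ref{pkl} we may take $a=u^i_{-k}b$ with $k\ge1$. Apply \eqref{enorm}. The
other vectors on its left side have smaller weight than $a$, and so does
$b$. Since $\Delta_i+(k-1)+\wt b=\wt a$, the first assertion follows.

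In a term of \eqref{esum} the level first falls and then rises, so it never
exceeds $n$. Terms passing through a negative level vanish. In the others
each $m_j$ has at most $n+1$ possible values, and $|m_j|\le n$. Finally,
$r+\sum_j\deg p_j\le\wt a$.
\end{proof}

\section{The effective spanning theorem}
We now prove our main estimate and derive the bounds used in the rest of the
paper.

\begin{thm}\label{tmain}
There is a constant $C_0\ge1$ with the following property. Let $n,p\in\N$
and $\rho\ge C_0(p+1)^2(n+1)^{2D-1}$. For every $(l,n)$-monomial $X$ with
$|X|\le p$ there are scalars $c_Y$, indexed by standard $(l,n)$-monomials
$Y$, such that
\[
X=\sum_Yc_YY\ \text{ on }W(l),\qquad
\sum_Y|c_Y|\,\rho^{|Y|}\le2\rho^{|X|}
\]
for every graded module $W$.
\end{thm}

\begin{proof}
We use induction on $|X|$. Sort $X$ by at most $p^2$ interchanges of
adjacent factors $J_m(u^i)J_{m'}(u^{i'})$ with $(m,i)>(m',i')$. An
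interchange alters only the level between the two factors, and does not
increase it. If that level becomes negative, the new monomial vanishes on
$W(l)$ and we stop.

Each interchange produces a commutator \eqref{ecomm} with $|m|\le n$. Its
$j$-th coefficient is $O((n+1)^j)$, and $u^i_ju^{i'}$ has weight
$\Delta_i+\Delta_{i'}-1-j$. Apply Lemma \ref{lnorm} to these finitely many
vectors. We find that the interchange contributes $(l,n)$-monomials of
weight at most $|X|-1$, with coefficients of absolute sum at most
$C'(n+1)^{2D-1}$. Hence, taking $C_0\ge2C'$, we have on $W(l)$
\[
X=X_0+\sum c_{X'}X',\qquad |X'|\le|X|-1,\qquad \sum|c_{X'}|\le\rho/2,
\]
where $X_0$ is zero or the standard rearrangement of $X$. By induction the
required sum is at most $\rho^{|X|}+(\rho/2)\cdot2\rho^{|X|-1}$.
\end{proof}

Let $W$ be of finite type. A standard $(0,n)$-monomial is a creating
monomial times a product of zero modes. So, as in [KL], every $w\in W$ can
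be written as $\sum Yw_Y$ with $Y$ creating and $w_Y\in W(0)$. Fix a norm on
$W(0)$, and put
\[
\rho_n=C(n+1)^{2D+1},\qquad
\|w\|_n=\inf\sum_Y\rho_n^{|Y|}\|w_Y\|,
\]
the infimum being over all such expressions. On each $W(l)$ this is a
quotient of a finite-dimensional normed space, hence a norm.

\begin{coro}\label{cnorm}
If $C$ is large enough, then for all $l,l'\le n$ the map
$J_{l-l'}(u^i):W(l)\to W(l')$ has norm at most $2\rho_n^{\Delta_i}$ for
$\|\cdot\|_n$. In particular, for homogeneous $a$, all eigenvalues of $o(a)$
on $W(n)$ have absolute value at most $C_a(n+1)^{(2D+2)\wt a}$.
\end{coro}

\begin{proof}
If $Y$ is creating and raises the level by $l$, then $J_{l-l'}(u^i)Y$ is a
$(0,n)$-monomial of weight at most $p=(n+1)D$. Choose $C$ so that Theorem
\ref{tmain} applies with $\rho=\rho_n$, and so that every $o(u^j)$ has norm
at most $C$ on $W(0)$. This gives the first assertion. The second then
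follows from Lemma \ref{lnorm}.
\end{proof}

We shall also need bounds that are uniform in $a$. For $v\in V$ let $\|v\|$
be the infimum of $\sum|c_Y|$ over all expressions $v=\sum c_YY\one$ with
$Y$ creating. \emph{We write $\E(k)$ for a bound of the form
$\exp((k+2)^A)$}, where $A\ge1$ may change from line to line but does not
depend on $k$ or on the vectors being estimated. A product of polynomially
many such bounds, with the same $A$, is again one.

\begin{prop}\label{pest}
If $a$, $b$ and $a_jb$ are homogeneous of weight at most $k$, then
\begin{equation}\label{eprod}
\|a_jb\|\le\E(k)\|a\|\,\|b\|.
\end{equation}
If $W$ is of finite type, there is $K$ such that for all $v\in V_{\le k}$
and all $n$,
\begin{equation}\label{etr}
|\tr_{W(n)}o(v)|\le\E(k)\|v\|\,e^{K\sqrt n}.
\end{equation}
\end{prop}

\begin{proof}
Let $v=Y\one$ have weight $k$, with $Y$ creating, and let $N\ge n+kD$. We
claim that every mode of $v$, acting between levels $l,l'\le n$, has norm at
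most $(2^{D+2}N\rho_N^D)^k$ for $\|\cdot\|_N$.

This is clear for $v=\one$. Otherwise write $v=J_{-s}(u)b=u_jb$, where $u$
is a basis vector, $s\ge1$ and $-s\le j<D$. The iterate formula reads
\[
(u_jb)_m=\sum_{i\ge0}(-1)^i\binom ji
\bigl(u_{j-i}b_{m+i}-(-1)^jb_{j+m-i}u_i\bigr).
\]
The intermediate levels are $l'-s-i$ and $l+\wt u-1-i$. Both are less than
$n+D$, and only $i<n+D$ contributes. For these $i$ the binomial coefficients
have absolute sum at most $2^DN^s$. Since $\wt b=k-s$, the claim follows by
induction from Corollary \ref{cnorm}.

For $W=V$ and $x\in V_{(l)}$ we have
$\|x\|\le\|x\|_N\le\rho_N^{lD}\|x\|$, and \eqref{eprod} follows.

For \eqref{etr}, take $N=n+kD$. The inequality $t^m\le(2m)!\,e^{\sqrt t}$
shows that the bound in the claim is at most $\E(k)e^{\sqrt n}$. Creating
monomials are counted by $\prod_{m\ge1}(1-q^m)^{-\dim U}$, so
$\dim W(n)=e^{O(\sqrt n)}$. A trace is at most the dimension times the
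operator norm.
\end{proof}

\section{Trace functions}
In this section we prove modular invariance. We first recall some notions
from [Z]. Put
\[
Y[a,w]=Y(e^{wL(0)}a,e^w-1)=\sum_ja[j]w^{-j-1},\qquad
\tw=\omega-\tfrac c{24}\one .
\]
This is a second vertex operator algebra structure on $V$. Its weight spaces
$V_{[k]}\subseteq V_{\le k}$ are the eigenspaces of
\[
L[0]=\tw[1]=L(0)+\sum_{n\ge1}\frac{(-1)^{n-1}}{n(n+1)}L(n).
\]
For $f$ meromorphic at $0$ put $a\la f\ra=\Res_wf(w)Y[a,w]$. Then
\begin{equation}\label{ebr}
[a\la f\ra,b\la g\ra]=\sum_{j\ge0}(a[j]b)\la f^{(j)}g/j!\ra,\qquad
(\tw[0]a)\la f\ra=-a\la f'\ra .
\end{equation}
Let $f_0=e^w/(e^w-1)$ and $\ell(a)=a\la f_0\ra$. Zhu's algebra is
$A(V)=V/O(V)$, where $O(V)$ is spanned by the vectors $a\la f_0'\ra b$, with
product $a*b=\ell(a)b$. The class of $\tw$ is central, and
$a*b-b*a\equiv a[0]b$ modulo $O(V)$.

Suppose that $f$ is holomorphic on $0<|w|\le1$ with a pole of order at most
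$s$, and put $\|f\|=\max_{|w|=1}|f|$. For $a\in V_{\le k_1}$,
$b\in V_{\le k_2}$ and $k=k_1+k_2+s$, we have
\begin{equation}\label{eres}
a\la f\ra b\in V_{\le k},\qquad
\|a\la f\ra b\|\le\E(k)\|a\|\,\|b\|\,\|f\| .
\end{equation}
This follows from \eqref{eprod} by computing the residue on $|w|=1$. Note
also that $a[j]b\in V_{\le k_1+k_2-j-1}$.

For $\Im\tau>0$ put $q=e^{2\pi i\tau}$, $\mu(\tau)=(1+|\tau|^2)/\Im\tau$ and
\[
\zeta(w,\tau)=f_0(w)-\frac12-\sum_{n\ge1}\frac{q^n}{1-q^n}(e^{nw}-e^{-nw}).
\]

\begin{de}
A \emph{one-point function} is a function $F(v,\tau)$, linear in $v\in V$
and holomorphic in $\tau$, such that
\begin{itemize}
\item[(T1)] $F(a\la f\ra b,\tau)=0$ whenever $f$ is elliptic for the lattice
$2\pi i(\Z+\Z\tau)$ and has poles only at lattice points;
\item[(T2)] $q\partial_qF(v,\tau)=F(\tw\la\zeta\ra v,\tau)$.
\end{itemize}
It is \emph{tempered} if there is $K$ with
$|F(v,\tau)|\le\E(k)\|v\|e^{K\mu(\tau)}$ for all $v\in V_{\le k}$ and all
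$\tau$. Denote by $\T$ the space of tempered one-point functions.
\end{de}

Conditions (T1) and (T2) are Zhu's axioms. We use two computations from
[Z, Sections 4.3 and 5.1] (see also [DLM]), neither of which involves a
cofiniteness condition. First, let $W$ be of finite type with $L(0)=h+n$ on
$W(n)$. Then
\[
F_W(v,\tau)=\tr_Wo(v)q^{L(0)-c/24}
\]
satisfies (T1) and (T2) as a formal series. Second, $SL_2(\Z)$ acts on
one-point functions by
$(F|\gamma)(v,\tau)=j(\gamma,\tau)^{-k}F(v,\gamma\tau)$ for $v\in V_{[k]}$,
where $j$ is the usual automorphy factor.

\begin{lem}\label{ltemp}
Each $F_W$ converges and lies in $\T$, and $\T$ is stable under $SL_2(\Z)$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{etr}, because
$\sum_ne^{K\sqrt n-2\pi ny}\le e^{K'(1+1/y)}$ and $\mu(\tau)$ is at least
each of $2$, $|\tau|$ and $1/\Im\tau$.

For the second, $\mu(\tau)/2$ is the hyperbolic cosine of the distance from
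$\tau$ to $i$, so $\mu(\gamma\tau)\le C_\gamma\mu(\tau)$. Also
$|j(\gamma,\tau)|^{-k}\le\mu^k\le k!\,e^\mu$. The projections of $V_{\le k}$
onto the spaces $V_{[j]}$ are the Lagrange interpolation polynomials in
$L[0]$ for the nodes $0,\dots,k$. By \eqref{eres} they have norm at most
$\E(k)$.
\end{proof}

Now assume that $\dim A(V)<\infty$. Let $P$ be the minimal polynomial of
$\tw$ in $A(V)$, let $r=\deg P$, and let $\Lambda$ be its companion matrix.
For $F\in\T$ and $y\ge1$ put
\[
N_k(y)=\sup\{|F(v,iy)|:v\in V_{\le k},\ \|v\|\le1\}.
\]

\begin{lem}\label{lode}
There is $\kappa\in\N$ such that, for $v\in V_{\le k}$ with $\|v\|\le1$, the
vector $\phi(y)=\bigl(F(\ell(\tw)^jv,iy)\bigr)_{0\le j<r}$ satisfies
\[
q\partial_q\phi=\Lambda\phi+\psi,\qquad
|\psi(y)|\le q\,\E(k)N_{k+\kappa}(y)\qquad(q=e^{-2\pi y},\ y\ge1).
\]
Moreover, $|F(x,iy)|\le C_x\,qN_{k_x}(y)$ for each $x\in O(V)$, with $C_x$
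and $k_x$ depending on $x$.
\end{lem}

\begin{proof}
Let $\F$ be the space of rational functions of $e^w$ that have poles only at
$e^w=1$ and vanish at $e^w=0$ and $e^w=\infty$. It contains $f_0'$, and it
is stable under differentiation and under multiplication by $f_0$ and its
derivatives.

A \emph{presentation} of $x\in V$ is an expression
$x=\sum_ta^t\la f_t\ra b^t$ with $f_t\in\F$. Its \emph{size} is
$\sum_t\|a^t\|\|b^t\|\|f_t\|$. Its \emph{degree} is the largest value of
(top weight of $a^t$) $+$ (top weight of $b^t$) $+$ (pole order of $f_t$).
Every element of $O(V)$ has a presentation.

For $f\in\F$, the maximum principle and the Schwarz lemma give
$|f(w)|\le\|f\|e^{1-|\Re w|}$ when $|\Re w|\ge1$. Hence the elliptic
function $\sum_{s\in\Z}f(w+2\pi is\tau)$, with $\tau=iy$, differs from $f$
by at most $Cq\|f\|$ on $|w|\le1$. By (T1) and \eqref{eres}, if $x$ has a
presentation of degree $k$ and size $S$, then
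\begin{equation}\label{epres}
|F(x,iy)|\le q\,\E(k)\,S\,N_k(y).
\end{equation}
This proves the last assertion.

We claim that $P(\ell(\tw))v$ has a presentation of degree $k+O(1)$ and size
at most $\E(k)$. By \eqref{ebr},
\[
\ell(v)\,a\la f\ra b=a\la f\ra\ell(v)b
+\sum_{j\ge0}(v[j]a)\la f_0^{(j)}f/j!\ra b .
\]
Here $\|f_0^{(j)}/j!\|=O(2^j)$ by Cauchy's estimate. So $\ell(v)$ raises the
degree of a presentation by at most $k+1$. If the new degree is at most
$k'$, the size is multiplied by at most $\E(k')$. The analogous statement
holds for $\ell(\tw)$. Again by \eqref{ebr},
\[
[\ell(\tw),\ell(v)]=-v\la2f_0f_0'\ra
+\sum_{j\ge1}(\tw[j]v)\la f_0^{(j)}f_0/j!\ra ,
\]
and all the functions on the right lie in $\F$. Since $v=\ell(v)\one$, the
vector $P(\ell(\tw))v$ equals $\ell(v)P(\ell(\tw))\one$ plus a fixed
combination of the vectors
$\ell(\tw)^j[\ell(\tw),\ell(v)]\ell(\tw)^{j'}\one$ with $j+j'<r$. The fixed
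vector $P(\ell(\tw))\one$ lies in $O(V)$. The claim follows.

Finally, $\zeta-f_0+\frac12$ is $O(q)$ on $|w|\le1$, and $F$ kills the image
of $\tw\la1\ra$ by (T1). So (T2) and \eqref{eres} give, for
$x\in V_{\le k}$,
\[
|q\partial_qF(x,iy)-F(\ell(\tw)x,iy)|\le q\,\E(k)\|x\|N_{k+2}(y).
\]
Apply this to $x=\ell(\tw)^jv$ for $j<r$, and apply \eqref{epres} to
$P(\ell(\tw))v$.
\end{proof}

\begin{thm}\label{tmod}
Let $V$ be $C_1$-cofinite with $\dim A(V)<\infty$. Then $\T$ is a
finite-dimensional representation of $SL_2(\Z)$ containing the trace
functions of all irreducible graded modules. If $A(V)$ is also semisimple,
these trace functions span $\T$.
\end{thm}

\begin{proof}
By Zhu's correspondence, the irreducible graded modules $M$ correspond to
the simple $A(V)$-modules $M(0)$. They are of finite type, so $F_M\in\T$.

Let $\sigma$ run over a coset of $\Z$ in the real line that contains no real
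part of a root of $P$. Let $\T_\sigma$ consist of the $F\in\T$ with
$N_k(y)\le\E(k)e^{-2\pi\sigma y}$ for $y\ge1$. Since $\mu(iy)\le2y$, these
subspaces exhaust $\T$.

Let $F\in\T_\sigma$, and solve the equation of Lemma \ref{lode} by variation
of constants. Integrate from $y=\infty$ on the generalized eigenspaces of
$\Lambda$ with $\Re\lambda<\sigma+1$, and from $y=1$ on the others. For
$v\in V_{\le k}$ we obtain
\[
\Bigl|F(v,iy)-\sum_{\lambda,j}t_{\lambda,j}(v)\,y^jq^\lambda\Bigr|
\le\E(k)\|v\|e^{-2\pi(\sigma+1)y}.
\]
Here $\lambda$ runs over the roots of $P$ with $\sigma<\Re\lambda<\sigma+1$,
and $j$ is less than the multiplicity of $\lambda$. (Roots with
$\Re\lambda<\sigma$ do not occur, since $F\in\T_\sigma$.) The coefficients
$t_{\lambda,j}(v)$ are unique, hence linear in $v$ and in $F$. They vanish
on $O(V)$ by Lemma \ref{lode}. Thus $\T_\sigma/\T_{\sigma+1}$ is
finite-dimensional, and it is zero unless the strip contains a root.

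Suppose that $A(V)$ is semisimple. Then $P$ has simple roots. Each
$t_{\lambda,0}$ kills all $a[0]b$ by (T1), so it is a symmetric functional
on $A(V)$. The differential equation gives
$t_{\lambda,0}(\tw*v)=\lambda t_{\lambda,0}(v)$. Hence $t_{\lambda,0}$ is a
combination of the functionals $\tr_{M(0)}o(\cdot)$ for which $\tw$ acts on
$M(0)$ as $\lambda$. By \eqref{etr}, the corresponding $F_M$ lie in
$\T_\sigma$ and have exactly these leading terms. So the $F_M$ span
$\T_\sigma$ modulo $\T_{\sigma+1}$.

It remains to prove, in general, that $\T_\sigma=0$ when $\sigma$ exceeds
the real parts of all roots. Let $F\in\T_\sigma$, and put
$B(k,n)=\sup_{y\ge1}e^{2\pi(\sigma+n)y}N_k(y)$. In Lemma \ref{lode} we now
have
\[
\phi(y)=2\pi\int_y^\infty e^{2\pi(t-y)\Lambda}\psi(t)\,dt,\qquad
\|e^{2\pi t\Lambda}\|\le Ce^{2\pi\sigma t}\quad(t\ge0).
\]
Therefore $B(k,n+1)\le\E(k)B(k+\kappa,n)$, with constants independent of
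$n$. Since $B(k,0)\le\E(k)$, it follows that
$\log B(k,n)\le(n+1)(k+n\kappa+2)^A$ for some $A$. So for fixed $v$,
\[
\log|F(v,iy)|\le C_vn^{A+1}-2\pi(\sigma+n)y\qquad(n\ge1,\ y\ge1).
\]
Taking $n=\lfloor(y/C_v)^{1/A}\rfloor$, we get
$|F(v,iy)|\le\exp(-\epsilon y^{1+1/A})$ for large $y$, with $\epsilon>0$.

Choose $\beta<1$ with $\beta(1+1/A)>1$, and put $\tau=i(1+s^\beta)$ for
$\Re s\ge0$. On this sector $\mu(\tau)=O(\Im\tau)$. So
$g(s)=F(v,\tau)e^{iK\tau}$ is bounded for large $K$, and it decays faster
than every exponential on the positive real axis. For each $m>0$, the
Phragm\'en--Lindel\"of principle, applied in the two quadrants and then in
the half-plane, gives $|g(s)e^{ms}|\le\sup|g|$. Letting $m\to\infty$ we get
$g=0$. Hence $F=0$.
\end{proof}

\section{Holomorphic vertex operator algebras}
\emph{In this section we assume that $A(V)=\C$.} This holds when $V$ is
holomorphic, that is, rational with $V$ as its only irreducible module.

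The class of $\omega$ in $A(V)$ is zero, so every nonzero graded submodule
of $V$ has lowest weight $0$. Thus $V$ is simple. By Zhu's correspondence it
is isomorphic to its contragredient. It therefore has a nondegenerate
symmetric invariant form with $(\one,\one)=1$ [FHL]. For $a$ of weight
$\Delta$,
\begin{equation}\label{einv}
(a_nu,u')=(-1)^\Delta\sum_{i\ge0}\frac1{i!}
\bigl(u,(L(1)^ia)_{2\Delta-n-2-i}u'\bigr).
\end{equation}

By Theorem \ref{tmod}, $F_V|\gamma=\chi(\gamma)F_V$ for a character $\chi$.
For the standard generators $S$ and $T$ we have $\chi(T)=e^{-2\pi ic/24}$,
and $\chi(S)=1$ because $F_V(\one,i)\ne0$. From $(ST)^3=S^2$ we get
$c\in8\Z$. Hence, for $v\in V_{[k]}$,
\[
\Phi(v)=\eta(\tau)^cF_V(v,\tau)
\]
is a holomorphic modular form of level one and weight $k+c/2$, and
$\Phi(\one)\ne0$.

\begin{lem}\label{lperp}
Let $\xi\in V_{(k)}$ be orthogonal to $C_2(V)$, and let $a$ be homogeneous.
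\begin{itemize}
\item[(i)] $L(n)\xi=0$ for $n=1$ and $n\ge3$, and $L(2)\xi$ is orthogonal
to $C_2(V)$.
\item[(ii)] $a_n\xi=0$ for $n\ge2\wt a$. If $\wt a=k$, then
$a_{2k-1}\xi=(-1)^k(a,\xi)\one$.
\item[(iii)] The map $J_{n-n'}(\xi):V_{(n)}\to V_{(n')}$ is zero if
$n+n'<k$. If $\xi$ is orthogonal to $C_1(V)$, it is also zero when $n+n'=k$
and $n,n'>0$.
\end{itemize}
\end{lem}

\begin{proof}
The space $C_2(V)$ contains all $a_{-m}b$ with $m\ge2$, contains $L(-1)V$,
and is stable under $L(-2)$. So (i) and (ii) follow from \eqref{einv}.

Let $u\in V_{(n)}$ and $u'\in V_{(n')}$. By skew-symmetry and \eqref{einv},
$(Y(\xi,z)u,u')$ is a combination of the numbers
$\bigl(\xi,(L(1)^iu)_mL(1)^ju'\bigr)$. Such a number can be nonzero only if
$m=n+n'-i-j-1-k$. If $n+n'<k$, then $m\le-2$. If $n+n'=k$, then either
$m\le-2$, or $m=-1$ and $i=j=0$. This proves (iii).
\end{proof}

Let $E_4$ and $E_6$ be the Eisenstein series with constant term $1$, and let
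$\wp$ be the Weierstrass function of $2\pi i(\Z+\Z\tau)$. With $x_1=qe^w$
and $x_2=e^{-w}$, so that $x_1x_2=q$, we have
\begin{equation}\label{ewp}
\wp=\frac1{12}+\sum_{m\ge1}\frac{m(x_1^m+x_2^m-2q^m)}{1-q^m}.
\end{equation}
The values of $\wp$ at the half-periods are
\[
e_1=-\tfrac16-4q+O(q^2),\qquad e_2,e_3=\tfrac1{12}\pm2q^{1/2}+O(q).
\]
They are the roots of $\Theta=4X^3-\frac1{12}E_4X+\frac1{216}E_6$.

Grade the polynomial ring $\C[E_4,E_6,X,t]$ by weight, with $X$ and $t$ of
weight $2$. On the larger ring $\C[[q]][X,t]$ let $\nu$ be the monomial
valuation with
\[
\nu(q)=2,\qquad\nu(X-\tfrac1{12})=1,\qquad\nu(t-\tfrac1{12})=2 .
\]
The elements $x_1+x_2$ and $x_1x_2$ are algebraically independent. So for
$G\in\C[[q]][X]$, formula \eqref{ewp} shows that $\nu(G)$ is the lowest
total degree in $x_1,x_2$ occurring in $G(\wp)$.

\begin{lem}\label{lzero}
Every nonzero homogeneous $G\in\C[E_4,E_6,X,t]$ satisfies
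\[
6\,\nu(G)\le\wt G+2\deg_XG+6\deg_tG .
\]
\end{lem}

\begin{proof}
Both sides are additive under products, so we may assume $G$ irreducible.
For $G=\Theta$ and for $G=12E_4t-E_6$ we have $\nu(G)=2$, and equality
holds.

Suppose that $G$ does not involve $t$ and is prime to $\Theta$. Put
$m=\deg_XG$ and $\nu=\nu(G)$. Then $G(e_1)G(e_2)G(e_3)$ is a nonzero modular
form of level one and weight $3\wt G$. The factors $G(e_2)$ and $G(e_3)$ are
$O(q^{\nu/2})$. Every coefficient of $G$ is $O(q^{(\nu-m)/2})$, and hence so
is $G(e_1)$. The valence formula gives $\nu+(\nu-m)/2\le3\wt G/12$, as
required. This proves the lemma for all $G$ not involving $t$.

Now let $s=\deg_tG>0$, with $G$ prime to $12E_4t-E_6$. Then
$G_1=E_4^sG|_{t=E_6/(12E_4)}$ is a nonzero polynomial in $E_4,E_6,X$ of
weight $\wt G+4s$, and $\deg_XG_1\le\deg_XG$. Since $E_6/E_4=1+O(q)$, we
have $\nu(G_1)\ge\nu(G)$. Apply the previous case to $G_1$.
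\end{proof}

For $a,b\in V$ consider the two-point function
\begin{multline}\label{etwo}
\eta^c\tr_VY(e^{wL(0)}a,e^w)Y(b,1)q^{L(0)-c/24}\\
=\prod_{m\ge1}(1-q^m)^c\sum_{n,n'\ge0}x_1^nx_2^{n'}
\tr_{V_{(n)}}J_{n'-n}(a)J_{n-n'}(b).
\end{multline}
By Zhu's recursion formulas [Z, Section 4.3], this is the Fourier expansion
of an elliptic function of $w$ with poles only at lattice points. Its polar
part and constant term at $w=0$ are those of $\Phi(Y[a,w]b)$. Its even part,
obtained by symmetrizing \eqref{etwo} in $x_1$ and $x_2$, is therefore a
polynomial $G(a,b)$ in $X=\wp$.

If $a\in V_{[k']}$ and $b\in V_{[k]}$, then $G(a,b)$ is a homogeneous
element of $\C[E_4,E_6,X]$ of weight $k+k'+c/2$. If $Y[a,w]b$ has a pole of
order at most $2m$, then $G(a,b)$ has degree at most $m$, and its
coefficient of $X^m$ is $\Phi(a[2m-1]b)$.

\begin{thm}\label{thol}
Let $V$ be $C_1$-cofinite with $A(V)=\C$. Then $V_{(k)}\subseteq C_2(V)$ for
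every $k>c/4$. In particular, every $C_1$-cofinite holomorphic vertex
operator algebra is $C_2$-cofinite.
\end{thm}

\begin{proof}
Let $0\ne\xi\in V_{(k)}$ be orthogonal to $C_2(V)$. We must show that
$k\le c/4$. Put $\xi_j=L(2)^j\xi$. Let $s$ be maximal with $\xi_s\ne0$, and
let $k'=k-2s$.

By Lemma \ref{lperp}(i), each $\xi_j$ is orthogonal to $C_2(V)$, and $L[0]$
acts on their span as $L(0)-\frac16L(2)$. It follows that
$e^{-L(2)/12}\xi_j\in V_{[k-2j]}$. Choose $a\in V_{[k']}$ whose component in
$V_{(k')}$ is not orthogonal to $\xi_s$, and put
\[
G=\sum_{j=0}^s\frac{t^j}{j!}\,G\bigl(a,e^{-L(2)/12}\xi_j\bigr)
=\sum_{j=0}^s\frac{(t-\frac1{12})^j}{j!}\,G(a,\xi_j).
\]
The first expression shows that $G$ is a homogeneous element of
$\C[E_4,E_6,X,t]$ of weight $k+k'+c/2$.

We now use the second expression. By Lemma \ref{lperp}(ii), $\deg_XG\le k'$,
and the coefficient of $t^sX^{k'}$ is a nonzero multiple of $\Phi(\one)$. So
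$G\ne0$. By Lemma \ref{lperp}(iii) and \eqref{etwo},
$\nu(G(a,\xi_j))\ge k-2j$, whence $\nu(G)\ge k$. Lemma \ref{lzero} now gives
\[
6k\le(k+k'+c/2)+2k'+6s=4k+c/2 .\qedhere
\]
\end{proof}

\begin{coro}\label{chol}
Under the same hypotheses, $U\subseteq V_{\le c/4}$. Moreover, $V$ is
spanned by the vectors $a^1_{-n_1}\cdots a^r_{-n_r}\one$ with
$a^j\in V_{\le c/4}$ and $n_1>\dots>n_r\ge1$.
\end{coro}

\begin{proof}
The first assertion holds because $C_2(V)\subseteq C_1(V)$. By [GN], vectors
of the stated form span $V$ whenever the $a^j$ range over a graded subspace
that spans $V$ modulo $C_2(V)$.
\end{proof}

\begin{rem}
Theorem \ref{thol} is sharp for every $c=8n$. For the lattice algebra
$V_{E_8}$, the weight $2$ part of $C_2$ is $L(-1)(V_{E_8})_{(1)}$, which
does not contain $\omega$. The quotient by $C_2$ is compatible with tensor
products. So for $V_{E_8}^{\otimes n}$ it is nonzero in weight $2n=c/4$.
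\end{rem}

\section{Unitary vertex operator algebras}
In this section $V$ is simple and unitary in the sense of [CKLW], and
nothing is assumed about $A(V)$. The passage below from polynomial to
optimal bounds is the method of [O], which builds on [CTW] and [CT]. We give
the details because [O] assumes strong rationality. The new ingredient is
the starting bound, which comes from Corollary \ref{cnorm}.

Recall that $V$ is spanned by the $L(-1)$-descendants of Hermitian
quasi-primary vectors $b$, and that $J_m(b)^*=J_{-m}(b)$ for these. We
choose the $u^i$ to be such vectors. We shall often use
$o(L(-1)a)=-(\wt a)\,o(a)$.

\begin{thm}\label{tuni}
Let $V$ be $C_1$-cofinite, simple and unitary, and let $W$ be an irreducible
unitary $V$-module. All vertex operators on $W$ satisfy polynomial energy
bounds. For $a\in V_{\le e}$ with $e\ge2$, the Hilbert space norm of $o(a)$
on $W(n)$ is at most $C_a(n+1)^{e-1}$.
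\end{thm}

\begin{proof}
Write $|T|_n$ for the Hilbert space norm of $T$ on $\bigoplus_{l\le n}W(l)$,
where $n\ge1$. By \eqref{enorm} with $k=1$, there are
$y_i\in V_{\le2\Delta_i}$ with
\[
o(y_i)\ge\sum_{m\ge0}J_m(u^i)^*J_m(u^i).
\]
Consider the finitely many pairs $(y,e)$ of the form $(y_i,2\Delta_i)$, or
$(u^i,\Delta_i)$ with $\Delta_i\ge2$. Let $R=R(n)$ be the least number
$R\ge n$ such that $|o(y)|_n\le R^e/n$ for all these pairs. The operators
$o(y)$ are self-adjoint, so their norms are their spectral radii. Corollary
\ref{cnorm} therefore gives
\begin{equation}\label{estart}
R(n)\le Kn^\sigma\qquad(n\ge1)
\end{equation}
for some $K\ge1$ and some $\sigma=\sigma_0\ge1$. With Lemma \ref{lnorm} and
adjunction, this already proves the polynomial energy bounds.

\emph{Step 1: if $a\in V_{\le e}$ and $e\ge2$, then
$|o(a)|_n\le C_aR^e/n$.}
It suffices to bound a sum \eqref{esum} with $m=0$. If $s=0$, this is a
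constant times a product of zero modes, each of norm at most
$R^{\Delta_i}/\sqrt n$. That suffices when there are at least two factors. A
single factor with $\Delta_i\ge2$ is covered by the definition of $R$. In
the remaining cases the product is at most $R\le R^2/n$.

Otherwise $1\le s<r$, and the sum is the average over $\theta\in[0,2\pi]$ of
$A_1^*\cdots A_s^*A_{s+1}\cdots A_r$. Here
$A_j=\sum_{m\ge0}\alpha_{j,m}e^{im\theta}J_m(u^{i_j})$ with
$|\alpha_{j,m}|\le C(m+1)^{\deg p_j}$. Put $e_j=\Delta_{i_j}+\deg p_j$. For
a unit vector $w$ of level at most $n$, the Cauchy--Schwarz inequality and
Parseval's identity give
\[
\|A_jw\|\le CR^{e_j},\qquad
\int_0^{2\pi}\|A_jw\|^2d\theta\le CR^{2e_j}/n .
\]
Use the second bound for $A_1$ and $A_r$, and the first for the other
factors.

\emph{Step 2: if $b$ is Hermitian quasi-primary of weight $d\ge2$, then
$|J_1(b)|_n\le C_bR^{d-1}$.}
By skew-symmetry, $b_0b\in L(-1)V$. So \eqref{ecomm} gives
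$[J_1(b),J_{-1}(b)]=o(a)$ with $a\in V_{\le2d-2}$. Let $\beta_l$ be the
squared norm of $J_1(b)$ on $W(l)$, which equals that of $J_{-1}(b)$ on
$W(l-1)$. Then $\beta_0=0$, and $\beta_{l+1}\le\beta_l+|o(a)|_n$ for $l<n$.
Now apply Step 1.

\emph{Step 3: if \eqref{estart} holds with $1\le\sigma\le\sigma_0$, then
$|o(b)|_n\le C_b(Kn^\sigma)^{d-1}$ for such $b$, with $C_b$ independent of
$K$ and $\sigma$.}
Let $w\in W(l)$, $l\le n$, be a unit eigenvector of $o(b)$ with eigenvalue
$\lambda$. The operators $U_t=e^{t(L(-1)-L(1))}$ are unitary on the Hilbert
completion of $W$ and preserve its smooth vectors. All modes act
continuously on these vectors, by the polynomial bounds. The functions
$g_m(t)=\la J_m(b)U_tw,U_tw\ra$, $|m|<d$, satisfy the closed system
\[
g_m'=(d-1+m)g_{m-1}+(d-1-m)g_{m+1},\qquad g_m(0)=\lambda\delta_{m,0}.
\]
So $g_1(t)=\lambda h_d(t)$, where $h_d$ depends only on $d$ and
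$h_d'(0)=d$. Fix $t$ with $h_d(t)\ne0$. By Step 2, with $p=\sigma(d-1)$,
\[
|g_1(t)|\le CK^{d-1}\la(L(0)+1)^pU_tw,U_tw\ra\le C'K^{d-1}n^p .
\]
The last inequality holds for a fixed integer $p\ge\sigma_0(d-1)$, because
$U_t^{-1}L(0)U_t$ is a combination of $L(0)$ and $L(\pm1)$, which have norm
$O(l+1)$ on $W(l)$. It then holds uniformly for smaller $p$ by Jensen's
inequality.

\emph{Conclusion.}
For each pair $(y,e)$, the operator $o(y)$ is a combination of zero modes of
Hermitian quasi-primary vectors of weight at most $e$. Those of weight at
most $1$ have norm $O(R)$. Thus \eqref{estart} implies
$|o(y)|_n\le C(Kn^\sigma)^{e-1}$, with $C$ independent of $K$ and $\sigma$.
We may assume $K\ge C$. As $e\le2D$, the definition of $R$ then gives
\eqref{estart} with the same $K$, and with $\sigma$ replaced by
$\sigma-(\sigma-1)/(2D)$. Iterating, we get $R(n)\le Kn$. Step 1 now
finishes the proof.
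\end{proof}

The exponent $e-1$ cannot be lowered for a nonzero Hermitian primary field
of weight $e$ [CTW, Section 3.1]. We use the following criterion
([CTW, Theorem 3.7] and its correction). A simple unitary vertex operator
algebra is strongly local if it is generated by $\omega$ and by Hermitian
primary vectors $b$ of weights $d\ge2$ for which $o(b)(L(0)+1)^{1-d}$ is
bounded.

\begin{coro}\label{cloc}
Every $C_1$-cofinite simple unitary vertex operator algebra is strongly
local, and hence generates a conformal net.
\end{coro}

\begin{proof}
Let $V^\natural$ be the moonshine module. The algebra $V\otimes V^\natural$
is simple, unitary and $C_1$-cofinite. By unitarity it is generated by its
conformal vector and its Hermitian primary vectors. Those of weight $1$ are
redundant. Indeed, choose a primary $b\in V^\natural_{(2)}$ with
$b_3b=\one$. Then $a\otimes\one=(\one\otimes b)_3(a\otimes b)$ for
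$a\in V_{(1)}$, and both factors are primary of weight at least $2$.

So $V\otimes V^\natural$ is strongly local by Theorem \ref{tuni} and the
criterion. Strong locality passes to unitary subalgebras and yields a
conformal net [CKLW, Theorems 7.1 and 6.8].
\end{proof}

\section{A minimal generating space for the moonshine module}
Let $V=V^\natural$. It is unitary and holomorphic with $c=24$ and
$V_{(1)}=0$, and it is $C_1$-cofinite [KL, Corollary 3.21]. Corollary
\ref{chol} places its generators in weights at most $6$. A closer look at
the two-point function determines them.

\begin{thm}\label{tmoon}
Let $U=V^\natural_{(2)}\oplus\{v\in V^\natural_{(3)}:L(1)v=0\}$. Then
$V^\natural_+=U\oplus C_1(V^\natural)$. Thus $U$ is a minimal generating
subspace of weak PBW-type, of dimension $196884+21296876$.
\end{thm}

\begin{proof}
Since $V_{(1)}=0$, the space $C_1(V)$ is zero in weight $2$ and equals
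$L(-1)V_{(2)}$ in weight $3$. It remains to exclude a nonzero
$\xi\in V_{(k)}$ orthogonal to $C_1(V)$, for $k=4,5,6$.

Such a vector is primary. By unitarity there is a primary $a\in V_{(k)}$
with $a_{2k-1}\xi=\xi_{2k-1}a=\one$. Both vectors lie in $V_{[k]}$, so
$G=G(a,\xi)$ has weight $12+2k$. By Lemma \ref{lperp}(iii), the series
\eqref{etwo} is $x_1^k+x_2^k$ plus terms of higher degree. Setting
$x_1=x_2=q^{1/2}$, we get
\begin{equation}\label{ehalf1}
G(e_2)=2q^{k/2}+O(q^{(k+1)/2}).
\end{equation}
Next expand the trace in \eqref{etwo} in powers of $q$, with $w$ fixed. The
vacuum contributes $e^{kw}(e^w-1)^{-2k}$, and $V_{(1)}$ contributes nothing.
At $w=\pi i$ this gives
\begin{equation}\label{ehalf2}
G(e_1)=(-\tfrac14)^k\bigl(1-24q+O(q^2)\bigr).
\end{equation}

Modulo $\Theta$, both $E_4$ and $E_6$ are polynomials in $A=12X$ and
$B=3X^2-E_4/48$, which have weights $2$ and $4$. Their values are
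\begin{align*}
A&=1+O(q^{1/2}),& B&=q^{1/2}+O(q)&&\text{at }X=e_2,\\
A&=-2(1+24q)+O(q^2),& B&=\tfrac1{16}(1-16q)+O(q^2)&&\text{at }X=e_1 .
\end{align*}
By \eqref{ehalf1}, modulo $\Theta$ we must have $G=2B^6$ if $k=6$,
$G=2AB^5$ if $k=5$, and $G=2A^2B^4+16hB^5$ for some $h\in\C$ if $k=4$.

Compare with \eqref{ehalf2} after multiplying by $16^k$. For $k=6$ and $k=5$
the constant terms give $2=4^6$ and $-4=-4^5$, which are false. For $k=4$ we
get
\[
8(1-16q)+h(1-80q)\equiv256(1-24q)\pmod{q^2}.
\]
The constant terms force $h=248$, and then the coefficients of $q$ are
$-19968$ and $-6144$. This contradiction proves the decomposition.

Minimality follows from [KL, Remark 3.6]. The dimensions follow from
$\dim V_{(2)}=196884$ and $\dim V_{(3)}=21493760$.
\end{proof}

\end{document}
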